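\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\ID}{\mathbb D}
\newcommand{\IP}{\mathbb P}
\newcommand{\LL}{\mathrm L}
\newcommand{\HH}{\mathrm H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\sN}{\mathsf N}
\newcommand{\sI}{\mathsf I}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sC}{\mathsf C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\on}{\overline n}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
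\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}

\title{Moving contact lines without surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A global existence theory is developed for the incompressible Navier--Stokes equations under gravity, when the free surface meets a sloping bed on which the fluid slips. There is no surface tension, and the contact angle is an unknown. In two dimensions, small perturbations of the rest state are shown to generate unique global strong solutions for every acute angle. The fluid comes to rest, but generically the contact angle does not return to its equilibrium value. The curvature then grows at least linearly in time, and the $\LL_1(0,t;\LL_\infty)$-norm of the velocity gradient grows like $\log t$. In three-dimensional channels with perfect slip and banks less steep than $60^\circ$, global existence and asymptotic stability are established for small data whose surface meets the bed at the equilibrium angle.
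\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to extend the global theory of viscous free surfaces to the case where the surface meets a solid, as it does on the shore of a lake.

For surfaces without boundary and without surface tension, the theory goes back to Beale~\cite{Be} and Solonnikov~\cite{So1}. Small solutions in a layer with gravity were shown to be global and to decay by Guo and Tice~\cite{GT1} and by Wang~\cite{Wa}. For infinite depth we refer to Saito and Shibata~\cite{SS} and to Danchin, Hieber, Mucha and Tolksdorf~\cite{DHMT}. The latter work is our starting point. There, a homogeneous version of the Da Prato -- Grisvard theorem yields
\begin{equation}\label{L1}
\int_0^\infty\|\nabla v\|_{\LL_\infty}\dd t\ll1,
\end{equation}
so that one system of Lagrangian coordinates serves for all times.

Much less is known in the presence of a contact line. Since the work of Huh and Scriven~\cite{HS} it is customary to let the fluid slip on the solid. For problems with surface tension, we mention Solonnikov~\cite{So2}, and the results for a right contact angle of Schweizer~\cite{Sc}, Wilke~\cite{Wi} and Watanabe~\cite{Wat}. General angles were reached in two dimensions by Guo and Tice~\cite{GT2,GT3}, with a dynamic law for the contact angle. The linear Stokes system with slip conditions in a wedge is studied in~\cite{KSW}, and a priori estimates for inviscid waves on a beach are given in~\cite{Po}. We know of no existence theorem, even local in time, for a Navier--Stokes flow with a moving contact line at an acute angle, either in three dimensions or in the absence of surface tension.

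\medskip
Let us describe the problem. Let $n\in\{2,3\}$. The coordinate $x_n$ is vertical, and if $n=3$ all functions are $2\pi$-periodic in $x_2$. The bed is the graph $x_n=B(x_1)$ of a smooth function with
\[
B<0\ \text{ in }(-1,1),\qquad B(\pm1)=0,\qquad \pm B'(\pm1)=\tan\alpha_\pm>0 .
\]
At rest the fluid fills $\Omega=\{|x_1|<1,\ B(x_1)<x_n<0\}$. We write $\Sigma$ for the flat surface, $W$ for the wetted bed and $\gamma=\gamma_+\cup\gamma_-$ for the shoreline. The downward unit normal of the bed is $\nu=\nu(x_1)$, and $\pi_\nu$ is the projection onto $\nu^\perp$. With $\ID(v)=Dv+(Dv)^\top$ and $\IT(v,p)=\ID(v)-p\Id$, the equations in the unknown domain $\Omega_t$ are
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tv+v\cdot\nabla v-\dv\IT(v,p)=0,\qquad \dv v&=0&&\text{in }\Omega_t,\\
\IT(v,p)\on+gx_n\on&=0&&\text{on }\Sigma_t,\\
v\cdot\nu=0,\qquad \pi_\nu\big(\ID(v)\nu+\beta v\big)&=0&&\text{on }W_t .
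\end{aligned}\right.
\end{equation}
The free surface $\Sigma_t$, with outward normal $\on$, and the wetted bed $W_t$ are transported by $v$. The constant $g>0$ is gravity, $p$ is the deviation from hydrostatic pressure, and $\beta\ge0$ is the friction coefficient. No contact angle is prescribed. If $\beta=0$, we assume that the graph of $B$ over $[-1,1]$ is not an arc of a circle.

For small $|z|$ the section of the basin at height $z$ is an interval with centre $\mathsf c(z)$ and half-width $\mathsf w(z)$, where $\mathsf c(0)=0$ and $\mathsf w(0)=1$. For $y\in\Sigma$, let $\mathcal X(y,z)$ be the point obtained from $y$ by replacing $y_1$ with $\mathsf c(z)+\mathsf w(z)y_1$ and the height with $z$. A small function $h$ on $\Sigma$ defines the fluid domain $\Omega_h$ with surface $\{\mathcal X(y,h(y)):y\in\Sigma\}$.

We assume $\alpha_\pm<\pi/n$, which is no restriction if $n=2$. We fix $a\in(0,1/4]$ such that
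\begin{equation}\label{exp}
r:=\frac n2+a<\frac{\pi}{2\alpha_\pm},\qquad\text{and set}\qquad s:=r+\frac12,\qquad b:=\frac n2-\frac34 .
\end{equation}

\begin{definition}\label{def}
A pair $(h_0,v_0)\in\HH^s(\Sigma)\times\HH^2(\Omega_{h_0})$ is \emph{admissible} if $|\Omega_{h_0}|=|\Omega|$, and $v_0$ is solenoidal, satisfies the last line of~\eqref{NS} and has no tangential stress on the free surface. Its size is $\delta:=\|h_0\|_{\HH^s}+\|v_0\|_{\HH^2}$.

A \emph{strong solution} is a solution of~\eqref{NS} for which there are $\mathrm C^1$-diffeomorphisms $X(t):\overline\Omega\to\overline{\Omega_t}$ in $\HH^{r+1}(\Omega)$, mapping $\Sigma$ to $\Sigma_t$ and $W$ to $W_t$, such that on bounded time intervals
\[
u:=X_t=v\circ X\in\LL_2(\HH^{r+1}),\qquad u_t\in\LL_2(\HH^1)\cap\LL_\infty(\LL_2),\qquad q:=p\circ X\in\LL_2(\HH^r).
\]
\end{definition}

Let $n=2$. Denote by $\vartheta_\pm(t)$ the contact angles, measured inside the fluid. Let $d_\pm(t)$ be the signed distance along the bed from the rest positions to the contact points, counted positively uphill. The long-time behaviour is governed by the vector $\kappa$ with components
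\[
\kappa_\pm:=\vartheta_\pm(0)-\alpha_\pm-\tfrac\beta2\,d_\pm(0).
\]

\begin{theorem}\label{T2}
Let $n=2$ and $\beta\ge0$. There are $\delta_0,\mu,C>0$ such that every admissible pair of size $\delta\le\delta_0$ generates a unique global strong solution. One has $\Omega_t=\Omega_{h(t)}$ and, for $t\geq0$ and $3/4\le\sigma\le s$,
\[
\|v(t)\|_{\HH^1(\Omega_t)}\le C\delta(1+t)^{-5/4},\qquad
\|h(t)\|_{\HH^\sigma}\le C\big(|\kappa|+\delta(1+t)^{-\mu}\big)(1+t)^{\sigma-3/2}.
\]
The contact angles tend to $\alpha_\pm+\kappa_\pm$, and the following alternative holds.
\begin{enumerate}
\item If $\kappa=0$, then $h(t)\to0$ in $\mathrm C^1$ and $\int_0^\infty\|\nabla v\|_{\LL_\infty}\dd t\le C\delta$.
\item If $\kappa\ne0$, there is $c>0$ such that, for all large $t$ and all $\theta\in(0,1]$,
\[
\sup_{y\ne y'}\frac{|\partial_1h(t,y)-\partial_1h(t,y')|}{|y-y'|^\theta}\ge ct^\theta,
\qquad
c\log t\le\int_0^t\|\nabla v\|_{\LL_\infty}\dd t'\le C\delta\log t .
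\]
\end{enumerate}
\end{theorem}

The second case is the generic one, and it occurs for arbitrarily small smooth data with $v_0=0$. Thus the rest state attracts all nearby solutions, while the curvature blows up in infinite time and~\eqref{L1} fails.

\begin{theorem}\label{T3}
Let $n=3$, $\beta=0$ and $\alpha_\pm<\pi/3$. There are $\delta_0,\mu,C>0$ with the following property. Let $(h_0,v_0)$ be admissible, of size $\delta\le\delta_0$, with $\int v_0\cdot\e_2\dd x=0$. Assume that the initial contact angle equals $\alpha_\pm$ along the respective contact line. Then there is a unique global strong solution. One has $\Omega_t=\Omega_{h(t)}$ and, for $3/4\le\sigma\le s$,
\[
\|v(t)\|_{\HH^1(\Omega_t)}\le C\delta(1+t)^{-7/4},\quad
\|h(t)\|_{\HH^\sigma}\le C\delta(1+t)^{\sigma-2-\mu},\quad
\int_0^\infty\|\nabla v\|_{\LL_\infty}\dd t\le C\delta .
\]
\end{theorem}

\begin{remark}
The condition on the momentum is removed by a Galilean transformation. The condition on the angle holds if the initial surface is flat, as it is in~\cite{DHMT}. By Lemma~\ref{angle} it is necessary for $h(t)$ to tend to zero in $\mathrm C^1$. We do not obtain global solutions in three dimensions when this condition fails or when $\beta>0$.
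\end{remark}

The proofs proceed as follows. For large times inertia is negligible, and the linearized surface evolves by $\eta_t+\cK\eta=0$, where $\cK$ is a positive compact operator. Oscillations of frequency $T$ relax in time $T$, so there is no spectral gap. We show that the range of $\cK$ is subject to a Robin condition on the shoreline. The part of the surface that violates this condition cannot relax, and it concentrates in a layer of width $1/t$.

The nonlinear terms feed this layer at a critical rate. They are controlled by an exact identity for the contact angle, due to Fricke, K\"ohne and Bothe~\cite{FKB}. Since~\eqref{L1} is false in general, we use Lagrangian coordinates only on intervals $[T,LT]$, with norms adapted to the frequency $T$, and relabel the fluid at the end of each interval. This iteration is in the spirit of the renormalization method of~\cite{BKL}. The balance between a growing and a decaying norm is reminiscent of~\cite{GT1}.

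Section~2 introduces the norms. The stationary Stokes system is studied in Section~3, and the operator $\cK$ in Section~4. Section~5 contains the nonlinear estimates and the local theory. The theorems are proved in Section~6.

\section{The functional setting}

We write $\|\cdot\|_\sigma$ for the norm of $\HH^\sigma(\Omega)$, and $|\cdot|_\sigma$ for that of $\HH^\sigma(\Sigma)$ or $\HH^\sigma(W)$. For $T\ge1$ set
\[
\|f\|_{j,T}:=T^{-a}\|f\|_{r+j}+T^b\|f\|_{3/4+j},\qquad
|f|_{j,T}:=T^{-a}|f|_{r+j}+T^b|f|_{3/4+j},
\]
\[
\sN_T(f):=T^{-a}|f|_s+T^{b+1/2}|f|_{3/4}.
\]
Constants in $\lesssim$ never depend on $T$. If $n=2$, the space $\LL_2(\gamma)$ is $\IR^2$.

\begin{lemma}\label{alg}
The following estimates hold.
\begin{enumerate}
\item $\|f\|_{\LL_\infty}\lesssim\|f\|_{0,T}$ and $\|f_1f_2\|_{0,T}\lesssim\|f_1\|_{0,T}\|f_2\|_{0,T}$.
\item If $F$ is smooth, $F(x,0)=0$, $j\in\{0,1\}$ and $\|f\|_{j,T}\le1$, then $\|F(\cdot,f)\|_{j,T}\lesssim\|f\|_{j,T}$.
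\item For functions on $\Sigma$ and $3/4\le\sigma\le s$,
\begin{gather*}
|f|_\sigma\lesssim T^{\sigma-\frac{n+1}2}\sN_T(f),\qquad |f|_{-1/2,T}\lesssim T^b|f|_{1/4}+T^{-1-a}|f|_s,\\
\|f\|_{\mathrm C^1}+|f|_{\frac{n+1}2}+T^{\frac{n-2}2}\|(f,\nabla f)\|_{\LL_2(\gamma)}\lesssim|f|_{1/2,T}\lesssim\sN_T(f).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|f\|_{\LL_\infty}\lesssim\|f\|_{3/4}^\theta\|f\|_r^{1-\theta}$ with $\theta=a/(a+b)$, and the powers of $T$ cancel. The rest of (1) and (2) follows by applying the usual tame product and composition estimates at both levels. Part (3) consists of interpolation inequalities. For the norm on $\gamma$, use that $\mathrm B^{1/2}_{2,1}(\Sigma)$ has traces in $\LL_2(\gamma)$.
\end{proof}

For $j\in\{0,1\}$, the trace operators and their standard right inverses are bounded between $\|\cdot\|_{j,T}$ and $|\cdot|_{j-1/2,T}$, uniformly in $T$. The next lemma allows us to pass between height functions and Lagrangian maps.

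\begin{lemma}\label{chart}
\begin{enumerate}
\item If $\sN_T(h)$ is small, there is a diffeomorphism $X_h:\Omega\to\Omega_h$ that maps $W$ into the bed and satisfies $X_h(y)=\mathcal X(y,h(y))$ on $\Sigma$ and $\|X_h-\id\|_{1,T}\lesssim\sN_T(h)$.
\item Let $X$ map $W$ into the bed, let $\eps:=\|X-\id\|_{1,T}$ be small, and set $\eta:=X_n|_\Sigma$. Then $X(\Omega)=\Omega_h$, where $|h|_0\simeq|\eta|_0$ and $\sN_{T'}(h)\lesssim\sN_{T'}(\eta)$ for all $T'\ge T$. If $|\Omega_h|=|\Omega|$, then $|\int_\Sigma\eta|\lesssim\eps|\eta|_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend $h$ to a function $\tilde h$ supported near $\Sigma$, and map $\mathcal X(y,z)$ to $\mathcal X(y,z+\tilde h)$.

For (2), write $X|_\Sigma=\mathcal X(Y,\eta)$. Then $|Y-\id|_{1/2,T}\lesssim\eps$ and $Y(\gamma_\pm)\subset\gamma_\pm$. Hence $Y$ is a diffeomorphism of $\overline\Sigma$, and $h=\eta\circ Y^{-1}$. Composition with $Y^{\pm1}$ is bounded on $\HH^\sigma$ for $0\le\sigma\le1$. If $n=3$ it is also bounded on $\HH^{1+a}$, because $(DY)^{-1}$ is bounded in $\LL_\infty\cap\HH^1$ and thus multiplies $\HH^a(\Sigma)$. Since $Dh\circ Y=D\eta\,(DY)^{-1}$, the tame product estimate gives
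\[
|h|_s\lesssim|\eta|_s+\eps T^a\|\nabla\eta\|_{\LL_\infty},
\]
and the bound for $\sN_{T'}(h)$ follows from Lemma~\ref{alg}. The volume condition reads $\int_\Sigma\int_0^h\mathsf w(z)\dd z=0$. It implies $|\int_\Sigma\eta\det DY|=|\int_\Sigma h|\lesssim|h|_0^2\lesssim\eps|\eta|_0$, and $|\det DY-1|\lesssim\eps$.
\end{proof}

\section{The Stokes system in a domain with a shoreline}

Let $V$ be the space of solenoidal fields in $\HH^1(\Omega)$ that are tangent to $W$, and let
\[
\fa(u,\varphi):=\frac12\int_\Omega\ID(u):\ID(\varphi)+\beta\int_Wu\cdot\varphi .
\]
Set $\Pi u:=(\int_\Omega u_2)\,\e_2$ if $n=3$, and $\Pi:=0$ if $n=2$. Our assumptions on the bed exclude all rigid motions tangent to $W$ on which $\fa$ vanishes, except for multiples of $\e_2$ when $n=3$. Korn's inequality therefore gives
\begin{equation}\label{korn}
\|u\|_1^2\lesssim\fa(u,u)+(\Pi u,u)+\|u\cdot\nu\|^2_{\LL_2(W)}\qquad(u\in\HH^1(\Omega)).
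\end{equation}
The same inequality holds in $X(\Omega)$ if $X$ is close to the identity in $\mathrm C^1$ and maps $W$ into the bed.

The subscript $\circ$ indicates mean value zero. The map $u\mapsto u_n|_\Sigma$ sends $V$ onto $\HH^{1/2}_\circ(\Sigma)$. Indeed, multiply an extension of the prescribed trace by a cut-off of $\partial_z\mathcal X$, which is tangent to the bed and has vertical component one. Then remove the divergence with Bogovski\u\i's operator.

We consider the system
\begin{equation}\label{S}
\left\{\begin{aligned}
\Pi u-\dv\IT(u,q)=f,\qquad\dv u&=d&&\text{in }\Omega,\\
\IT(u,q)\e_n&=\mathsf t&&\text{on }\Sigma,\\
u\cdot\nu=m,\qquad\pi_\nu\big(\IT(u,q)\nu+\beta u\big)&=l&&\text{on }W.
\end{aligned}\right.
\end{equation}

\begin{proposition}\label{reg}
Let $f\in\HH^{r-1}$, $d\in\HH^r$, $\mathsf t,l\in\HH^{r-1/2}$ and $m\in\HH^{r+1/2}$, with $l$ tangential. Then~\eqref{S} has a unique solution in $\HH^{r+1}\times\HH^r$, and for $\sigma\in\{3/4,r\}$
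\begin{equation}\label{Sreg}
\|u\|_{\sigma+1}+\|q\|_\sigma\lesssim\|f\|_{\sigma-1}+\|d\|_\sigma+|\mathsf t|_{\sigma-1/2}+|l|_{\sigma-1/2}+|m|_{\sigma+1/2}.
\end{equation}
Moreover, the orthogonal projection $\IP$ of $\LL_2(\Omega)$ onto the space $H$ of solenoidal fields tangent to $W$ maps $\HH^1(\Omega)$ boundedly into $V$.
\end{proposition}

If the normal velocity is prescribed on $\Sigma$ instead of the normal stress, a compatibility condition appears.

\begin{proposition}\label{robin}
There are constants $c_\pm$ such that the operator $\ell\phi:=(\partial_1\phi-c_\pm\phi)|_{\gamma_\pm}$ has the following properties.
\begin{enumerate}
\item If $(u,q)\in\HH^{r+1}\times\HH^r$ solves~\eqref{S} with $m=l=0$ and $\mathsf t$ vertical, then $\ell(u_n|_\Sigma)=0$.
\item Let $\phi\in\HH^s_\circ(\Sigma)$ with $\ell\phi=0$. Let $u$ minimize $\fa(u,u)+(\Pi u,u)$ among the fields in $V$ with $u_n|_\Sigma=\phi$, and let $q$ be the associated pressure of mean zero. Then $\|u\|_{r+1}+\|q\|_r\lesssim|\phi|_s$.
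\end{enumerate}
\end{proposition}

We use Kondrat'ev's theory of corners~\cite{Ko}; see~\cite{Da,KMR} and, for the Stokes system with these boundary conditions,~\cite{MR,OS}. The form we need is as follows.

\smallskip
\emph{Consider a weak solution of the plane Stokes system, or of the Laplace equation, in a curvilinear polygon, with one of the above boundary conditions (respectively a Dirichlet or Neumann condition) on each side. Let $1<r<2$, and let the data have the regularity in Proposition~\ref{reg}. Suppose that at each corner:
\begin{itemize}
\item every solution of the homogeneous principal problem in the tangent sector for which $u$ is homogeneous of degree $\lambda$, $0<\operatorname{Re}\lambda\le r$, logarithmic factors being allowed, is a polynomial;
\item some affine $u$ with the actual corner value, and some constant $q$, match at the corner the divergence, the stress data, and the $1$-jets of the data for $u$.
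\end{itemize}
Then $(u,q)\in\HH^{r+1}\times\HH^r$, with norm bounded by those of the data and of the weak solution.}
\smallskip

This is the usual weighted regularity theorem. After the affine field is subtracted, Hardy's inequality puts the data in the homogeneous weighted spaces, and fractional orders follow by interpolation.

\begin{proof}[Proof of Propositions~\ref{reg} and~\ref{robin}]
Weak solutions exist by~\eqref{korn}. They satisfy~\eqref{Sreg} with $\sigma=0$, if $\HH^{-1}$ and $\HH^{-1/2}$ are read as the duals of $\HH^1$ and $\HH^{1/2}$. By interpolation it suffices to treat $\sigma=r$.

\subsection*{Step 1: The sector}
Use polar coordinates $(\rho,\varphi)$ in a sector of opening $\alpha$, with the bed at $\varphi=0$. For $\lambda\ne1$ the slip conditions on the bed force the stream function to be
\[
\rho^{\lambda+1}\big(A_1\sin(\lambda+1)\varphi+A_2\sin(\lambda-1)\varphi\big).
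\]
If the side $\varphi=\alpha$ is free of stress, a nontrivial solution requires
\[
\sin2\lambda\alpha+\lambda\sin2\alpha=0 .
\]
The real part of the left-hand side is positive for $0<\operatorname{Re}\lambda\le\pi/(2\alpha)$. If that side also carries slip conditions, one needs $\sin(\lambda+1)\alpha\,\sin(\lambda-1)\alpha=0$. Apart from $\lambda=1$, the roots with positive real part are at least $\pi/\alpha-1>\pi/(2\alpha)$.

For $\lambda=1$ the stream function is $\rho^2(A_1\sin2\varphi+A_2\varphi)$, and the pressure is a constant plus a multiple of $A_2\log\rho$. Since $\sin2\alpha\ne0$, both sets of conditions give $A_1=A_2=0$. The first leaves no solution. The second leaves only the constant pressure, with no associated logarithmic solution.

For the Laplacian, the first positive exponent is $\pi/\alpha$ for Neumann conditions and $\pi/(2\alpha)$ for mixed conditions. By~\eqref{exp}, the first hypothesis above holds in all cases.

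\subsection*{Step 2: The affine problem}
For~\eqref{S}, the matching conditions are five linear equations for $Du$ and $q$. They are uniquely solvable, because the homogeneous system has only the zero solution by Step~1. The same is true for the two Laplace problems.

In Proposition~\ref{robin}, write the plane gradient $Du$ at a corner as a symmetric matrix plus $\varpi$ times the rotation by $\pi/2$. As $\sin2\alpha\ne0$, the trace of the symmetric part and its shear components along the two sides can be prescribed freely. The shear along $\Sigma$ vanishes, so $\partial_1u_n=\varpi$. The shear along $W$ is a fixed multiple of the velocity along the bed. Differentiating $u\cdot\nu=0$ along the bed then shows that $\varpi$ is a fixed multiple of that velocity, which equals $u_n/\sin\alpha$. Hence the affine problem is solvable if and only if $\partial_1u_n=c_\pm u_n$, whatever the divergence is. This proves Proposition~\ref{robin}(1), and the Stokes estimates for $n=2$.

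\subsection*{Step 3: Three dimensions}
Expand in Fourier series in $x_2$. For the mode $k$, the component $u_2$ solves a Neumann problem in the cross-section, and $(u_1,u_3,q)$ solves the plane problem. The terms containing $k$ are treated as data. They do not affect the condition $\ell\phi=0$, by Step~2. We obtain first $u_2\in\HH^2$, then the regularity of $(u_1,u_3,q)$, and then $u_2\in\HH^{r+1}$. With norms taken on the cross-section,
\[
\|u\|_{r+1}+\|q\|_r\lesssim\text{data}+\langle k\rangle\big(\|u\|_r+\|q\|_{r-1}\big)+\langle k\rangle^2\|u\|_{r-1}.
\]
By interpolation the last terms may be replaced with $\langle k\rangle^r(\|u\|_1+\langle k\rangle\|u\|_0+\|q\|_0)$. This is the energy norm of $\langle\partial_2\rangle^r(u,q)$. As $\langle\partial_2\rangle^r$ commutes with the problem, the estimate for weak solutions bounds it by the data. Summation over $k$ finishes the Stokes estimates.

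Finally, $\IP\Phi=\Phi-\nabla\psi$, where $\Delta\psi=\dv\Phi$, $\psi|_\Sigma=0$ and $\partial_\nu\psi=\Phi\cdot\nu$ on $W$. The same steps, with interpolation at $\sigma=1$, give $\|\psi\|_2\lesssim\|\Phi\|_1$.
\end{proof}

\section{The relaxation semigroup}

For $\zeta\in\LL_2(\Sigma)$, let $u$ be the weak solution of~\eqref{S} with $\mathsf t=-g\zeta\e_n$ and all other data zero. Define
\[
\cK\zeta:=-u_n|_\Sigma .
\]
Constants are absorbed by the pressure, so $\cK1=0$. On $\LL_{2,\circ}(\Sigma)$ the operator $\cK$ is self-adjoint, compact and positive. Let $\cD^\sigma$ be the associated Hilbert scale, with norm $|\cK^{-\sigma}\zeta|_0$.

\begin{proposition}\label{scale}
With equivalent norms, $\cD^\sigma=\HH^\sigma_\circ(\Sigma)$ for $0\le\sigma<3/2$, and
\[
\cD^s=\{\phi\in\HH^s_\circ(\Sigma):\ell\phi=0\}.
\]
\end{proposition}

\begin{proof}
Call the last space $R$. The normal traces of $V$ fill $\HH^{1/2}_\circ$. By~\eqref{korn}, $(\cK\zeta,\zeta)$ is therefore equivalent to the squared norm of $\zeta$ in $(\HH^{1/2}_\circ)'$. Duality and interpolation identify $\cD^\sigma$ for $|\sigma|\le1/2$.

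In particular $\cK:(\HH^{1/2}_\circ)'\to\HH^{1/2}_\circ$ is an isomorphism. By Propositions~\ref{reg} and~\ref{robin}, so is $\cK:\HH^{s-1}_\circ\to R$. We interpolate between these two maps. The first-order condition $\ell\phi=0$ is lost below the exponent $3/2$, see~\cite{Se}. The condition on the mean is handled by the projection $\phi\mapsto\phi-\chi\int\phi$, where $\chi\in\mathrm C_c^\infty(\Sigma)$ has integral one. For $1/2<\sigma<3/2$ we find that $\cK$ is an isomorphism from $\cD^{\sigma-1}$ onto $\HH^\sigma_\circ$, whence $\cD^\sigma=\HH^\sigma_\circ$. Finally $s-1<3/2$, so $\cD^s=\cK\HH^{s-1}_\circ=R$.
\end{proof}

The following estimate measures the effect of a violated Robin condition.

\begin{proposition}\label{semi}
Let $f\in\HH^s_\circ(\Sigma)$, $\tau\ge1$ and $0\le t\le\tau$. Then
\[
|\e^{-t\cK}f|_s+t^{s-3/4}|\e^{-t\cK}f|_{3/4}\lesssim|f|_s+\tau^{s-3/2}\|\ell f\|_{\LL_2(\gamma)}=:A .
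\]
\end{proposition}

\begin{proof}
Choose $\chi\in\mathrm C_c^\infty([0,1))$ with $\chi(0)=0$, $\chi'(0)=1$ and $\int\chi=0$. Define $f^\sharp$ through its Fourier coefficients in $x_2$ (only $k=0$ occurs if $n=2$):
\[
f^\sharp_k(x_1):=\sum_\pm\mp(\ell f|_{\gamma_\pm})_k\,\lambda_k^{-1}\chi\big(\lambda_k(1\mp x_1)\big),\qquad\lambda_k:=\max\{\tau,|k|\}.
\]
Then $f^\sharp$ has mean zero and $\ell f^\sharp=\ell f$. Its $k$-th mode has $\HH^\sigma$-norm at most $C\lambda_k^{\sigma-3/2}|(\ell f)_k|$. Since $\|\ell f\|_{\HH^{s-3/2}(\gamma)}\lesssim|f|_s$, we get
\[
|f^\sharp|_\sigma\lesssim\tau^{\sigma-s}A\qquad(0\le\sigma\le s).
\]
By Proposition~\ref{scale}, $f-f^\sharp$ has norm $\lesssim A$ in $\cD^s$. Its contribution is estimated by the spectral theorem. The semigroup is bounded on $\HH^{3/4}_\circ$ and on $\HH^{s-1}_\circ$. Hence $t^{s-3/4}|\e^{-t\cK}f^\sharp|_{3/4}\lesssim A$, and
\[
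|\e^{-t\cK}f^\sharp|_s\le|f^\sharp|_s+\int_0^t|\cK\e^{-t'\cK}f^\sharp|_s\dd t'\lesssim|f^\sharp|_s+t|f^\sharp|_{s-1}\lesssim A.\qedhere
\]
\end{proof}

Let $L\ge2$. The symbol $C_L$ denotes constants that may depend on $L$, while all other constants are independent of $L$. On an interval $[T,t_1]\subset[T,LT]$ we set
\[
[f]_j:=T^{1/2}\Big(\int_T^{t_1}|f|_{j,T}^2\dd t\Big)^{1/2},\qquad\sY(\zeta):=\sup_{[T,t_1]}\sN_T(\zeta)+[\zeta]_{-1/2}.
\]
We use $[f]_j$ in the same way for functions on $\Omega$.

\begin{proposition}\label{max}
If $\zeta$ and $\varrho$ have mean zero and $\zeta_t+\cK\zeta=\varrho$, then
\[
\sY(\zeta)\le C_L\big(\sN_T(\zeta(T))+[\varrho]_{1/2}\big).
\]
\end{proposition}

\begin{proof}
We have
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\zeta\|^2_{\cD^{3/4}}+\|\zeta\|^2_{\cD^{1/4}}\le\|\varrho\|_{\cD^{5/4}}\|\zeta\|_{\cD^{1/4}} .
\]
By Proposition~\ref{scale}, this bounds $T^{b+1/2}$ times the norm of $\zeta$ in $\LL_\infty(\HH^{3/4})\cap\LL_2(\HH^{1/4})$ as required. Next, Proposition~\ref{semi} with $\tau=LT$ and Lemma~\ref{alg}(3) give
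\[
T^{-a}|\e^{-t\cK}f|_s\le C_L|f|_{1/2,T}\qquad(0\le t\le LT).
\]
Duhamel's formula then bounds $\sup T^{-a}|\zeta|_s$. The estimate of $[\zeta]_{-1/2}$ follows from these bounds and Lemma~\ref{alg}(3).
\end{proof}

\section{The free boundary problem in Lagrangian coordinates}

Let $X=\id+\xi$ map $W$ into the bed. We put
\begin{gather*}
A:=(DX)^{-1},\qquad J:=\det DX,\qquad\sC:=JA^\top,\qquad P:=J^{-1}DX,\qquad\eta:=X_n|_\Sigma,\\
\IT_X(u,q):=Du\,A+(Du\,A)^\top-q\Id .
\end{gather*}
System~\eqref{NS} is equivalent to $X_t=u$ together with
\begin{equation}\label{SX}
\left\{\begin{aligned}
\Pi u-\dv\big(\IT_X(u,q)\sC\big)=f,\qquad\operatorname{tr}(Du\,A)&=0&&\text{in }\Omega,\\
\big(\IT_X(u,q)+g\zeta\Id\big)\sC\e_n&=0&&\text{on }\Sigma,\\
u\cdot\nu(X)=0,\qquad\pi_{\nu(X)}\big(\IT_X(u,q)\sC\nu+\beta|\sC\nu|u\big)&=0&&\text{on }W,
\end{aligned}\right.
\end{equation}
where $f=\Pi u-Ju_t$ and $\zeta=\eta$. Let $\fa_X$ be the pull-back of the form $\fa$ of the domain $X(\Omega)$. The fields $P\Phi$ with $\Phi\in V$ are exactly the pull-backs of the solenoidal $\HH^1$-fields on $X(\Omega)$ that are tangent to the bed. They satisfy $P\Phi\cdot\sC\e_n=\Phi_n$.

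\subsection{Nonlinear estimates}

\begin{lemma}\label{pert}
There is $\eps_0>0$, independent of $T$, with the following property. If $\|\xi\|_{1,T}\le\eps\le\eps_0$, $f\in\HH^{r-1}$ and $\zeta\in\HH^{s-1}$, then the weak solution of~\eqref{SX} is unique and satisfies
\[
\|u\|_{1,T}+\|q\|_{0,T}\lesssim|\zeta|_{-1/2,T}+\|f\|_{-1,T},\qquad
|u_n+\cK\zeta|_{1/2,T}\lesssim\eps|\zeta|_{-1/2,T}+\|f\|_{-1,T}.
\]
\end{lemma}

\begin{proof}
Uniqueness follows from~\eqref{korn}. Write~\eqref{SX} in the form~\eqref{S}, applying $\pi_\nu$ to the last condition. The force becomes $f+\dv F$, and $\mathsf t=-g\zeta\e_n+\mathsf t'$. Each of $F,d,\mathsf t',l$ is a sum of products $c\,G$, or the trace of such a sum. Here $c$ is a smooth function of $(x,\xi,D\xi)$ that vanishes for $(\xi,D\xi)=0$, and $G$ is one of $Du$, $u$, $q$ or an extension of $\zeta$. Further, $m=u\cdot(\nu-\nu(X))$. By Lemma~\ref{alg},
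\[
\|F\|_{0,T}+\|d\|_{0,T}+|\mathsf t'|_{-1/2,T}+|l|_{-1/2,T}+|m|_{1/2,T}\lesssim\eps\big(\|u\|_{1,T}+\|q\|_{0,T}+|\zeta|_{-1/2,T}\big).
\]
Estimate~\eqref{Sreg} holds at both levels, hence in the $T$-dependent norms with a uniform constant. A Neumann series gives a solution and the first bound. For the second, subtract the solution that defines $\cK\zeta$.
\end{proof}

We decrease $\eps_0$ below when necessary.

\subsection{The fixed point procedure}

\begin{proposition}\label{local}
Let $T\ge1$. Let $X_0$ map $W$ into the bed, with $\|X_0-\id\|_{1,T}\le\eps_0/2$. Let $u_0\in P_0V$ satisfy $\|u_0\|_1\le K$ and
\begin{equation}\label{comp}
\Big|\fa_{X_0}(u_0,P_0\Phi)+g\int_\Sigma X_{0,n}\Phi_n\Big|\le K\|\Phi\|_0\qquad(\Phi\in V).
\end{equation}
Then there is a unique strong solution with these data on an interval of length $\tau=\tau(T,K)>0$. Moreover, $U:=P^{-1}u$ satisfies $U_t\in\mathrm C(H)$.
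\end{proposition}

\begin{proof}
In this proof constants may depend on $T$ and $K$, and the initial time is $0$. The shear $\Psi(x):=x-B(x_1)\e_n$ flattens the bed. Let $\mathbb E$ be the space of fields
\[
z\in\LL_2(\HH^{r+1})\quad\text{with}\quad z_t\in\LL_2(\HH^1)\cap\LL_\infty(\LL_2),\qquad z_n|_W=0 .
\]
Given $z\in\mathbb E$, define $X$ by $\Psi(X)=\Psi(X_0)+\int_0^tz$. It maps $W$ into the bed. We solve, with $U(0)=P_0^{-1}u_0$,
\begin{equation}\label{weak}
(MU_t,\Phi)+\fb(t;U,\Phi)+g\int_\Sigma\eta\,\Phi_n=0\qquad(\Phi\in V),
\end{equation}
where $M:=JP^\top P$ and $\fb(t;U,\Phi):=\fa_X(PU,P\Phi)+(JP_tU,P\Phi)$. We then set $u:=PU$ and $\tilde z:=D\Psi(X)u$. Fixed points of $z\mapsto\tilde z$ are strong solutions, and conversely.

\subsubsection*{The linear problem}
Recall Lions' theorem~\cite{LM}. Let $\fb_0$ be a bounded form on $V$ that is coercive modulo $\LL_2$. If $G\in\HH^1(V')$ and the equation $(M_0U_t,\cdot)+\fb_0(U,\cdot)=G$ is solvable for $U_t(0)$ in $H$, then its solution satisfies
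\begin{equation}\label{lions}
U_t\in\LL_2(V)\cap\mathrm C(H),\qquad(M_0U_t)_t\in\LL_2(V'),
\end{equation}
with bounds that are uniform for $\tau\le1$.

For $z=0$ this applies to~\eqref{weak} by~\eqref{comp}. Together with Lemma~\ref{pert} it gives a field $z^*:=\tilde z\in\mathbb E$. In particular $u_0\in\HH^{1+r/2}$, by the trace theorem in time.

We now take $z$ in the ball of radius $R$ about $z^*$, with $z(0)=z^*(0)$. Fix $r'\in(n/2,r)$. Interpolation gives, for some $\theta>0$,
\begin{equation}\label{small}
\|X-X_0\|_{\LL_\infty(\HH^{r+1})}+\|z\|_{\LL_2(\HH^{r'+1})}+\|z_t\|_{\LL_2(\HH^{3/4})}+\|z-z(0)\|_{\LL_\infty(\HH^{3/2})}\le C_R\tau^\theta .
\end{equation}
Freeze $M$ and $\fb$ at $t=0$. The initial compatibility persists, as $P_t(0)U(0)\in\LL_2$. We claim that the two error terms have norm $C_R\tau^\theta$ as maps from the class~\eqref{lions} to $\HH^1(V')$.

Since $\HH^{r'}$ multiplies $\HH^1$, products of two $\HH^1$-functions lie in $\HH^{1/4}$, and $\|Dz_t\|_{-1/4}\lesssim\|z_t\|_{3/4}$, we have
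\[
|\partial_t\fb(t;U,\Phi)|\le C_R\big(\|z\|_{r'+1}+\|z_t\|_{3/4}\big)\|U\|_1\|\Phi\|_1 .
\]
This and~\eqref{small} settle the error in $\fb$.

For the error in $M$, note that $M_0-\Id$ is small in $\LL_\infty$ and $\nabla M_0\in\LL_p$ for some $p>n$. Proposition~\ref{reg} gives $\|\Phi\|_1\lesssim\|\IP M_0\Phi\|_1+\|\Phi\|_0$ on $V$, and positivity removes the last term. The same holds along the segment from $\Id$ to $M_0$, so $\IP M_0$ is invertible on $V$. We may thus write
\[
((M-M_0)U_t,\Phi)=(M_0U_t,\mathcal S\Phi),\qquad\mathcal S:=(\IP M_0)^{-1}\IP(M-M_0).
\]
The norm of $\mathcal S$ on $V$ is $\lesssim\|M-M_0\|_r$. Also $\|M_t\|_{\LL_2(\LL_\infty)}\le C_R\tau^\theta$. The claim follows. For small $\tau$, a Neumann series solves~\eqref{weak} in the class~\eqref{lions}, with a bound independent of $R$.

\subsubsection*{Contraction}
We have $u_t=PU_t+P_tU$. By~\eqref{small}, the term $P_tU$ is small in $\LL_2(\HH^1)$ and close to its initial value in $\LL_\infty(\LL_2)$. Lemma~\ref{pert}, applied at almost every time, bounds $(u,q)$ in $\LL_2(\HH^{r+1}\times\HH^r)$. Hence $\|\tilde z\|_{\mathbb E}$ is bounded independently of $R$, and the ball is invariant for $R$ large and $\tau$ small.

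All coefficients are smooth functions of $(X,DX)$, and~\eqref{small} holds for differences with an additional factor $\|z^1-z^2\|_{\mathbb E}$. The same estimates therefore give
\[
\|\tilde z^1-\tilde z^2\|_{\mathbb E}\le C_R\tau^\theta\|z^1-z^2\|_{\mathbb E}.
\]
This yields existence. Any strong solution lies in such a ball for some $R$, which gives uniqueness.
\end{proof}

Condition~\eqref{comp} does not depend on the labelling of the fluid, and it holds for admissible data with $K\lesssim\delta$. Indeed, after integration by parts, only the boundary term
\[
\int_{\Sigma_0}\big(\on\cdot\ID(v_0)\on+gx_n\big)\,\varphi\cdot\on
\]
remains. It equals $\int\nabla p_0\cdot\varphi$, where $p_0$ is an $\HH^1$-extension of the bracket. Changes of labels of class $\HH^{r+1}$ preserve the spaces in Definition~\ref{def}.

\subsection{Energy estimates}

From now on the data are as in Theorem~\ref{T2} or~\ref{T3}. If $n=3$, testing with $\e_2$ shows that $\int_{\Omega_t}v_2=0$ for all $t$. The quantity
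\[
\cE:=\|v\|^2_{\HH^1(\Omega_t)}+\|\partial_tv\|^2_{\LL_2(\Omega_t)}+|h|_0^2
\]
does not depend on the labelling.

\begin{lemma}\label{energy}
Assume that $\|\xi\|_{1,T}+\|v\|_{\HH^1(\Omega_t)}\le\eps_0$ on $[T,t_1]$, and that $[u]_1\le1$. Then, for $T\le t\le t'\le t_1$,
\[
\cE(t')+\int_t^{t'}\big(\|v\|^2_{\HH^1(\Omega_t)}+\|\partial_tv\|^2_{\HH^1(\Omega_t)}+\|u_t\|_1^2\big)\lesssim\cE(t).
\]
\end{lemma}

\begin{proof}
In this proof, norms and the form $\fa$ refer to $\Omega_t$, and a dot denotes the material derivative. Put $G:=Dv$ and $w:=\partial_tv=\dot v-Gv$. Then $w\circ X=PU_t$, so $w$ is solenoidal and tangent to the bed. Choose $p>n$ with $\HH^r\subset\mathrm W^1_p$, and let $\Lambda:=\|G\|_{\mathrm W^1_p}$. By Lemma~\ref{alg}, $\Lambda\lesssim T^a\|u\|_{1,T}$, so that $\int\Lambda^2\lesssim T^{2a-1}\le1$. Moreover $\|G\varphi\|_1\lesssim\Lambda\|\varphi\|_1$.

The weak formulation is
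\begin{equation}\label{euler}
\int_{\Omega_t}(w+Gv)\cdot\varphi+\fa(v,\varphi)+g\int_{\Sigma_t}x_n\,\varphi\cdot\on=0 .
\end{equation}
Taking $\varphi=v$ gives $\|v\|_1\lesssim\|w\|_0+|h|_0$, after the cubic term is absorbed. It also gives
\begin{equation}\label{basic}
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\|v\|_0^2+g\int_\Sigma\int_0^hz\,\mathsf w(z)\dd z\Big)+\fa(v,v)=0 .
\end{equation}

Now differentiate~\eqref{euler} with $\varphi\circ X=P\Phi$ and $\Phi$ fixed. Then $\dot\varphi=G\varphi$, the flux of $\varphi$ through each material surface element is constant, and $\dot G=D\dot v-G^2$. By~\eqref{lions} we may afterwards take $\Phi=U_t$. The result is
\begin{multline*}
\frac12\frac{\mathrm d}{\mathrm dt}\|w\|_0^2+\fa(w,w)=-\int_{\Omega_t}\big(Gw+\dot Gv+G\dot v+G^\top Gv\big)\cdot w\\
-\fa(Gv,w)-\fa(v,Gw)-\fa'(v,w)-g\int_{\Sigma_t}v_n\,w\cdot\on .
\end{multline*}
Here $\fa'$ arises from the coefficients of $\fa_X$, and $|\fa'(v,w)|\lesssim\Lambda\|v\|_1\|w\|_1$. We have $\|\dot v\|_1\le\|w\|_1+C\Lambda\|v\|_1$ and $\HH^1\subset\LL_4$. The right-hand side is therefore at most
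\[
C\|v\|_1\|w\|_1^2+C(1+\Lambda)\|v\|_1\|w\|_1 .
\]
If $n=3$, then $|\int w_2|=|\int(Gv)_2|\lesssim\|v\|_1^2$. So~\eqref{korn} gives in both dimensions
\[
\frac{\mathrm d}{\mathrm dt}\|w\|_0^2+c\|w\|_1^2\lesssim(1+\Lambda^2)\|v\|_1^2 .
\]
Adding a large multiple of~\eqref{basic}, we obtain a functional $\tilde\cE\simeq\cE$ with
\[
\tilde\cE'+c\big(\|v\|_1^2+\|w\|_1^2\big)\lesssim\Lambda^2\tilde\cE .
\]
Gronwall's lemma and the bound for $\|\dot v\|_1$ complete the proof.
\end{proof}

\subsection{The contact angle}

The following identity was found in~\cite{FKB}. We give the short proof in our setting.

\begin{lemma}\label{angle}
Along the particle paths on the contact line of a strong solution,
\[
\frac{\mathrm d}{\mathrm dt}(\on\cdot\nu)=\frac\beta2\,v\cdot\on .
\]
Hence the contact angle is constant along these paths if $\beta=0$. If $n=2$, then $\vartheta_\pm(t)=\alpha_\pm+\kappa_\pm+\frac\beta2d_\pm(t)$.
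\end{lemma}

\begin{proof}
Since $u\in\LL_2(\mathrm C^1(\overline\Omega))$, the boundary conditions hold up to the contact line for almost all $t$. The unit normal $N$ of a material hypersurface obeys $\dot N=-G^\top N+(N\cdot GN)N$. Applying this to $\on$ and $\nu$, and writing $\ID=\ID(v)$, we get
\[
\frac{\mathrm d}{\mathrm dt}(\on\cdot\nu)=-\on\cdot\ID\nu+\tfrac12\big(\on\cdot\ID\on+\nu\cdot\ID\nu\big)\,\on\cdot\nu .
\]
The stress conditions say that $\ID\on=(\on\cdot\ID\on)\on$ and $\ID\nu=(\nu\cdot\ID\nu)\nu-\beta v$. Use each of them for one half of $\on\cdot\ID\nu$. This gives the identity. Finally $\on\cdot\nu=-\cos\vartheta$, and $v\cdot\on=\dot d_\pm\sin\vartheta_\pm$ if $n=2$.
\end{proof}

On $\gamma_\pm$ the contact angle is a smooth function of $(h,\nabla h)$. It equals $\alpha_\pm$ at the origin, has a nonzero derivative in $\partial_1h$ there, and is even in $\partial_2h$ if $n=3$. Put $\kappa:=0$ if $n=3$. Lemma~\ref{angle} gives, on $\gamma$,
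\[
|\partial_1h|\lesssim|\kappa|+|h|\quad(n=2),\qquad|\partial_1h|\lesssim|h|+|\partial_2h|^2\quad(n=3).
\]
Let $h^\circ$ be $h$ minus its mean value. By Lemma~\ref{alg}(3), in both dimensions,
\begin{equation}\label{defect}
T^{\frac{n-2}2}\|\ell h^\circ\|_{\LL_2(\gamma)}\lesssim|\kappa|+\big(T^{-3/4}+\sN_T(h)\big)\sN_T(h).
\end{equation}

\section{Proof of the global existence results}

\subsection*{Step 1: Existence on one interval}
Assume that the solution is known at a time $T\ge1$, and set
\[
\sN:=\sN_T(h(T)),\qquad\sI:=T^{b+1/2}\cE(T)^{1/2}.
\]
Relabel the fluid so that $X(T)=X_{h(T)}$. Then $\eta(T)=h(T)$. Let $\eps\le\min\{\eps_0/2,1\}$, and consider an interval $[T,t_1]\subset[T,LT]$ on which the solution exists and
\begin{equation}\label{boot}
\sup_{[T,t_1]}\big(\|\xi\|_{1,T}+\|v\|_{\HH^1(\Omega_t)}\big)+[u]_1\le\eps .
\end{equation}
Such an interval exists if $\sN+\sI$ is small enough.

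Lemma~\ref{energy} gives $T^{b+1/2}\|u_t\|_{\LL_2(T,t_1;\HH^1)}\lesssim\sI$. If $n=3$, then $\int Ju_2=0$, so that $|\Pi u|\lesssim\eps\|u\|_0$. As $J$ multiplies $\HH^1$ with norm $\lesssim T^a$, the force in~\eqref{SX} satisfies
\[
\|\Pi u-Ju_t\|_{-1,T}\lesssim\eps\|u\|_{1,T}+T^b\|u_t\|_1 .
\]
Since $\eta_t=u_n|_\Sigma$, Lemma~\ref{pert} yields
\begin{equation}\label{main}
\eta_t+\cK\eta=\varrho,\qquad[\varrho]_{1/2}\lesssim\eps\sY(\eta)+\sI,\qquad[u]_1\lesssim\sY(\eta)+\sI .
\end{equation}
By Lemma~\ref{chart}(2), the mean of $\eta$ is at most $C\eps|\eta^\circ|_0$. Thus $\eta$ and $\eta^\circ$ have comparable norms. Proposition~\ref{max} gives $\sY(\eta)\le C_L(\sN+\eps\sY(\eta)+\sI)$. If $\eps$ is small in terms of $L$, we conclude that
\begin{equation}\label{step}
\sY(\eta)+[u]_1\le C_L(\sN+\sI).
\end{equation}
Now $\xi(t)=\xi(T)+\int_T^tu$, and $\|v\|_{\HH^1}\lesssim\sI$. So the left-hand side of~\eqref{boot} is at most $C_L(\sN+\sI)$, which is below $\eps/2$ if $\sN+\sI$ is small.

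As long as~\eqref{boot} holds, $u$ is bounded in $\LL_2(\HH^{r+1})\cap\HH^1(\HH^1)$, hence in $\LL_\infty(\HH^{3/2})$. Therefore $u_t=(\partial_tv+v\cdot\nabla v)\circ X$ is bounded in $\LL_\infty(\LL_2)$. This controls the constant in~\eqref{comp}. By Proposition~\ref{local} and continuity, the solution exists on $[T,LT]$ and satisfies~\eqref{boot}--\eqref{step} there.

\subsection*{Step 2: The end of the interval}
Let $\sN'$ and $\sI'$ be the quantities corresponding to the time $LT$. Write
\[
\eta^\circ(t)=\e^{-(t-T)\cK}h^\circ(T)+\zeta(t).
\]
Proposition~\ref{max}, \eqref{main} and~\eqref{step} give $\sN_{LT}(\zeta(LT))\le C_L(\eps\sN+\sI)$.

For the first term, apply Proposition~\ref{semi} with $\tau=LT$ and $t=(L-1)T\ge\tau/2$. As $s-3/4=a+b+1/2$, we find
\[
\sN_{LT}\big(\e^{-(L-1)T\cK}h^\circ(T)\big)\lesssim(LT)^{-a}|h(T)|_s+(LT)^{\frac{n-2}2}\|\ell h^\circ(T)\|_{\LL_2(\gamma)} .
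\]
We use~\eqref{defect} for the last term and Lemma~\ref{chart}(2) to return to the height function. Assuming $\sN\le\eps$, we obtain
\begin{equation}\label{rec1}
\sN'\le\big(C_0L^{-a}+C_L(\eps+T^{-3/4})\big)\sN+C_L\big(\sI+|\kappa|\big),
\end{equation}
where $C_0$ does not depend on $L$.

For the energy, Lemma~\ref{energy} gives
\[
T\,\cE(LT)\lesssim\int_T^{LT}\cE\dd t\lesssim\cE(T)+\int_T^{LT}|\eta|_0^2\dd t\lesssim T^{-2b-1}\big(\sI^2+\sY(\eta)^2\big).
\]
Hence
\begin{equation}\label{rec2}
\sI'\le C_LT^{-1/2}(\sN+\sI).
\end{equation}

\subsection*{Step 3: Iteration}
Fix $L$ with $C_0L^{-a}\le1/8$. Let $C_L\ge1$ serve in both~\eqref{rec1} and~\eqref{rec2}. Then fix $\eps$ small and $T_0$ large. For $T\ge T_0$ the quantity $\mathsf Q:=\sN+4C_L\sI$ satisfies
\[
\mathsf Q'\le\tfrac12\mathsf Q+C_L|\kappa|,
\]
provided that $\mathsf Q$ is below the threshold of Step~1.

Shift time so that the data are prescribed at $T_0$, and put $T_j:=L^jT_0$. From now on constants may depend on $L$ and $T_0$. By~\eqref{euler} and~\eqref{comp}, the initial value of $\partial_tv$ has $\LL_2$-norm $\lesssim\delta$. So $\mathsf Q_0+|\kappa|\lesssim\delta$. If $\delta$ is small, induction shows that the solution is global and that
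\[
\mathsf Q_j\le2^{-j}\mathsf Q_0+2C_L|\kappa| .
\]
Uniqueness follows from Proposition~\ref{local}.

Let $\mu:=\log2/\log L$. On $[T_j,T_{j+1}]$, estimate~\eqref{step} and Lemmas~\ref{alg} and~\ref{chart} give
\[
|h(t)|_\sigma\lesssim\mathsf Q_jT_j^{\sigma-\frac{n+1}2},\qquad\|h(t)\|_{\mathrm C^1}\lesssim\mathsf Q_j,\qquad\int_{T_j}^{T_{j+1}}\|\nabla v\|_{\LL_\infty}\dd t\lesssim\mathsf Q_j .
\]
By~\eqref{rec2}, $\|v(t)\|_{\HH^1}\lesssim\delta T_j^{-b-1}$. This proves Theorem~\ref{T3} and all upper bounds in Theorem~\ref{T2}. As $h(t)\to0$ uniformly, Lemma~\ref{angle} gives $\vartheta_\pm(t)\to\alpha_\pm+\kappa_\pm$.

\subsection*{Step 4: The lower bounds}
Let $n=2$ and, say, $\kappa_+\ne0$. Constants may now depend on the solution. The inclination of the surface at the right contact point tends to $|\kappa_+|$ in modulus. So $|\partial_1h(t,1)|\ge c_1>0$ for large $t$. On the other hand,
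\begin{equation}\label{H1}
\int_\Sigma|\partial_1h(t)|^2\le C/t .
\end{equation}
Suppose that the $\theta$-H\"older seminorm of $\partial_1h(t)$ equals $K$. Then $|\partial_1h|\ge c_1/2$ on an interval of length $\min\{2,(c_1/2K)^{1/\theta}\}$. By~\eqref{H1} this length is at most $C/t$, whence $K\ge ct^\theta$.

Finally, $\|h(t)\|_{\mathrm C^{1,a}}\lesssim|h(t)|_s\lesssim t^a$. For large $t$ there is thus an arc of $\Sigma_t$ of length $c/t$, ending at the contact point, whose inclination lies between $|\kappa_+|/2$ and $2|\kappa_+|$ in modulus. Suppose that
\[
\int_t^{t'}\|\nabla v\|_{\LL_\infty}\dd t''\le|\kappa_+|/8 .
\]
At time $t'$ the transported arc then has length at least $c/(2t)$, and inclination at least $|\kappa_+|/4$ in modulus. Therefore $\int_\Sigma|\partial_1h(t')|^2\ge c'/t$, and~\eqref{H1} forces $t'\le C't$. It follows that every interval $[t,2C't]$ with $t$ large contributes at least $|\kappa_+|/8$ to $\int\|\nabla v\|_{\LL_\infty}$. This gives the logarithmic lower bound and completes the proof of Theorem~\ref{T2}.\qed

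\end{document}
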